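\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem{theore}{Theorem}
\renewcommand{\thetheore}{\Alph{theore}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{exmp}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Isospectrality and commensurability]{Isospectrality and
commensurability of thin hyperbolic surfaces}
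\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from hyperbolic and translation equivalence of curves, we study
coincidences between the lengths of curves on two different surfaces. We
prove that for every genus $g$ there is $\varepsilon>0$ such that two
isospectral closed hyperbolic surfaces of genus $g$ with a closed
geodesic shorter than $\varepsilon$ are commensurable. We also show that
the isospectral pairs of a given genus form finitely many algebraic
families.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge 2$, let $G=\pi_1(S)$
and let $C$ be the set of nontrivial conjugacy classes of $G$. A point
$X$ of the Teichm\"uller space $\cT(S)$ assigns to each $\gamma\in C$ the
length $\ell_X(\gamma)$ of its closed geodesic. The function $\ell_X$
determines $X$, but its values exhibit coincidences of two kinds.

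The first kind concerns different curves on one surface. By the work of
Horowitz~\cite{Ho} and Randol~\cite{Ra}, arbitrarily many classes can
have the same length for every $X$. Leininger~\cite{Le} studied this
relation of \emph{hyperbolic equivalence}. Kapovich, Levitt, Schupp and
Shpilrain~\cite{KLSS} studied its counterpart for actions on trees,
\emph{translation equivalence}, and carried identities between lengths to
the trees in the boundary of $\cT(S)$. Here we use the passage to that
boundary to study the second kind of coincidence, which concerns curves
on different surfaces.

\begin{defn}
We say that $X,Y\in\cT(S)$ are \emph{isospectral} if for every $t>0$ the
finite sets $\ell_X^{-1}(t)$ and $\ell_Y^{-1}(t)$ have the same
cardinality. Two hyperbolic surfaces are \emph{commensurable} if they
have isometric finite covers.
\end{defn}

By Huber's theorem~\cite{Hu}, isospectrality is equivalent to the
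equality of the spectra of the Laplacians. Since the spectrum determines
the genus, nothing is lost by working with a single $S$.

Isospectral surfaces need not be isometric. The first examples are due to
Vign\'eras~\cite{Vi}, and the construction of Sunada~\cite{Su} produces
continuous families of such pairs. The surfaces in each of these pairs
are commensurable, and it is a well-known open question whether
\emph{isospectral hyperbolic surfaces are always commensurable};
see~\cite{Re2}.

Reid~\cite{Re1} proved that they are if one of them is arithmetic, and
Prasad and Rapinchuk~\cite{PR} obtained far-reaching results for other
arithmetic locally symmetric spaces. In higher rank the answer can be
negative~\cite{LSV}. There are only finitely many arithmetic surfaces of
each genus~\cite{Bo}. For the remaining surfaces, McKean~\cite{Mc} proved
that a surface has finitely many isospectral partners, and
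Wolpert~\cite{Wo} proved that a generic surface has none besides itself.
These results do not say how the partners of a surface are related to it
when they do exist.

We answer the question outside a compact part of each moduli space.

\begin{theor}\label{A}
For every $g\ge 2$ there is $\varepsilon(g)>0$ with the following
property. If a closed orientable hyperbolic surface $X$ of genus $g$ has
a closed geodesic of length less than $\varepsilon(g)$, then every
hyperbolic surface isospectral to $X$ is commensurable with $X$.
\end{theor}

No genericity is assumed in Theorem~\ref{A}, and nothing is assumed about
the trace field. It applies to non-isometric pairs, which occur
arbitrarily far out in moduli space (Example~\ref{ex:sunada}). It implies
that near infinity in moduli space every isospectral pair consists of two
covers of a common base, as in Sunada's construction.

\begin{cor}
If $\varepsilon(g)$ is chosen small enough, then in the situation of
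Theorem~\ref{A} the two surfaces cover a common hyperbolic orbifold, with
degree at most $168(g-1)$.
\end{cor}

\begin{proof}
By \cite{Bo} we may take $\varepsilon(g)$ smaller than the systoles of
all arithmetic surfaces of genus $g$. By Margulis' theorem~\cite{Ma}, the
commensurator of the Fuchsian group of $X$ in $Isom(\HH)$ is then
discrete. It contains a conjugate of the group of the other surface, and
its coarea is at least $\pi/42$. Both surfaces have area $4\pi(g-1)$.
\end{proof}

The conclusion also spreads along families into the thick part.

\begin{cor}
Let $(X_t,Y_t)$ be a real-analytic family of isospectral pairs in
$\cT(S)\times\cT(S)$, parametrized by a connected manifold. If the
surfaces $X_t$ do not stay in a compact subset of moduli space, then
$X_t$ and $Y_t$ are commensurable for every $t$.
\end{cor}

\begin{proof}
By Mumford's compactness criterion and Theorem~\ref{A}, the conclusion
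holds on a nonempty open set of parameters. Now $X$ and $Y$ are
commensurable if and only if there is an isomorphism $\phi$ between
finite index subgroups of $G$ with $\ell_Y\circ\phi=\ell_X$. There are
countably many $\phi$, and each of them defines a closed analytic set of
parameters. By Baire's theorem one of these sets has an interior point,
so it contains all $t$.
\end{proof}

The first ingredient in the proof of Theorem~\ref{A} is a finiteness
theorem for isospectral pairs.

\begin{notation}\label{bers}
Fix a Bers constant $B=B(g)\ge1$, so that every point of $\cT(S)$ has a
pants decomposition with curves of length at most $B$. For a pants
decomposition $P$ of $S$, choose Fenchel--Nielsen twist parameters
$\tau_X(c)$, $c\in P$, measured in units of length. The \emph{Bers
region} of $P$ is
\[
\cF_P=\{X\in\cT(S):\ 0\le\tau_X(c)\le\ell_X(c)\le B\ \text{ for all }
c\in P\}.
\]
There are finitely many Bers regions whose union meets every orbit of the
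mapping class group. We refer to Buser~\cite{Bu} for these facts and for
the collar lemma.
\end{notation}

\begin{theor}\label{B}
Let $P$ and $P'$ be pants decompositions of $S$. There are finitely many
bijections $f_1,\dots,f_N:C\to C$ such that every isospectral pair
$(X,Y)\in\cF_P\times\cF_{P'}$ satisfies $\ell_Y\circ f_i=\ell_X$ for some
$i$.
\end{theor}

For a given bijection $f$, the condition $\ell_Y\circ f=\ell_X$ is
algebraic in the traces and implies isospectrality. Thus, up to changes
of markings, the isospectral pairs of genus $g$ form finitely many
algebraic families.

On compact subsets of $\cT(S)\times\cT(S)$ such a statement follows from
the Noetherian argument of Wolpert~\cite{Wo}, see also
\cite[Chapter~10]{Bu} and the quantitative results of Parlier~\cite{Pa}.
We use their idea. That argument needs a lower bound on the systole,
because on a thin surface the twist around a short geodesic is invisible
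in the beginning of the length spectrum (Example~\ref{ex:twist}). We
replace compactness by a property of the order relation that underlies
hyperbolic equivalence. Write $\gamma\preceq_P\delta$ if
$\ell_X(\gamma)\le\ell_X(\delta)$ for all $X\in\cF_P$.

\begin{theor}\label{C}
The relation $\preceq_P$ is a well-quasi-order. That is, every infinite
sequence $\gamma_1,\gamma_2,\dots$ in $C$ has two terms with $i<j$ and
$\gamma_i\preceq_P\gamma_j$.
\end{theor}

Here is how Theorem~\ref{A} follows. By Theorem~\ref{B}, a sequence of
thinner and thinner counterexamples may be assumed to be matched by a
single bijection $f$. Take a curve that crosses the pinched geodesics,
and let it wind around them independently at each crossing. Passing to
the limit, we find that $f$ maps the resulting family of curves into
finitely many families of the same kind. A theorem of Laurent~\cite{La}
turns the equality of lengths into an identity between two Laurent
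polynomials with positive coefficients. From this identity we read off
that certain configurations of lines in the two universal covers are
congruent, and these congruences give a common finite cover.

We do not settle the commensurability question in the remaining compact
part of moduli space, and our proof gives no value for $\varepsilon(g)$.

The paper is organized as follows. Section~2 contains length estimates
that are uniform over a Bers region. In Section~3 we prove
Theorems~\ref{C} and~\ref{B}. Section~4 deals with pinching and Section~5
with the trace identities that it produces. Theorem~\ref{A} is proved in
Section~6. Examples and open problems are collected in Sections~7 and~8.

\section{Lengths in a Bers region}

We begin with a classical formula for translation lengths. A
\emph{chain} is a sequence $(L_j)_{j\in\ZZ}$ of geodesic lines in $\HH$,
at positive distance from each other, such that $L_j$ separates $L_{j-1}$
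from $L_{j+1}$. Orient $L_j$ to the left of a path that crosses it
towards $L_{j+1}$. Let $d_j$ be the distance from $L_j$ to $L_{j+1}$. The
\emph{offset} $s_j$ is the signed distance along $L_j$ from the foot of
its common perpendicular with $L_{j-1}$ to the foot of its common
perpendicular with $L_{j+1}$.

The numbers $d_j,s_j$ determine the chain up to an orientation-preserving
isometry. A reflection changes the signs of all the offsets. Reversing
the order of the lines does not change the offset on any line. Put
\[
D(s)=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad
H(d)=\begin{pmatrix}\cosh(d/2)&\sinh(d/2)\\ \sinh(d/2)&\cosh(d/2)
\end{pmatrix}.
\]
These matrices translate along two perpendicular geodesics. Suppose that
an orientation-preserving isometry takes each $L_j$ to $L_{j+r}$, where
$r\ge1$. Moving a frame along the lines and their common perpendiculars
shows that it is conjugate to $D(s_1)H(d_1)\cdots D(s_r)H(d_r)$. Hence
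its translation length $\ell$ satisfies
\begin{equation}\label{phi}
2\cosh(\ell/2)=\Phi(d,s):=\tr\prod_{j=1}^rD(s_j)H(d_j)
=\sum_{\sigma\in\{\pm1\}^r}\ \prod_{j=1}^r
e^{\sigma_js_j/2}\,h_j(\sigma_j\sigma_{j+1}).
\end{equation}
Here the indices are taken modulo $r$, and $h_j(1)=\cosh(d_j/2)$,
$h_j(-1)=\sinh(d_j/2)$. All the terms of the sum are positive. In
particular,
\begin{equation}\label{bounds}
\prod_{j=1}^r2\sinh(d_j/2)\cosh(s_j/2)\le\Phi(d,s)\le
\prod_{j=1}^r2\cosh(d_j/2)\cosh(s_j/2).
\end{equation}

\begin{notation}\label{winding}
A \emph{multicurve} $\mu$ is a nonempty set of disjoint, pairwise
non-isotopic, essential simple closed curves. Let $\gamma\in C$ have
geometric intersection number $r=i(\gamma,\mu)>0$, and let $X\in\cT(S)$.
The lifts of the geodesics of $\mu$ that cross an axis of $\gamma$ form a
chain of period $r$, the \emph{$\mu$-chain} of $\gamma$. Number the
crossings from $1$ to $r$, and let $c_j\in\mu$ be the curve met at the
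$j$-th one.

For $m\in\ZZ^r$ let $\gamma[m]\in C$ be obtained from $\gamma$ by making
$m_j$ additional left turns around $c_j$ at the $j$-th crossing. This
class does not depend on $X$. Its $\mu$-chain has the same distances
$d_j$ as that of $\gamma$, and has offsets $s_j+m_j\ell_X(c_j)$.
\end{notation}

For the rest of this section we fix a pants decomposition $P$. For
$c\in P$ and $X\in\cF_P$ put
\[
w_X(c)=\max\{0,\log(1/\ell_X(c))\},\qquad
W_X(\gamma)=2\sum_{c\in P}i(\gamma,c)\,w_X(c).
\]
We use the word \emph{piece} for objects of the following two kinds.
\begin{itemize}
\item A homotopy class $\alpha$ of essential oriented arcs in a pair of
pants of $S-P$, whose endpoints may slide on the boundary. If $\alpha$
joins $c$ to $c'$ and its orthogeodesic representative has length $d$,
we put $e_X(\alpha)=d-w_X(c)-w_X(c')$.
\item A class $\alpha\in C$ that is disjoint from $P$ and is not a power
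of a curve of $P$. In this case we put $e_X(\alpha)=\ell_X(\alpha)$.
\end{itemize}

\begin{lem}\label{pieces}
The following hold.
\begin{enumerate}
\item There is $e_0>0$ such that $e_X(\alpha)\ge e_0$ for all pieces
$\alpha$ and all $X\in\cF_P$.
\item For each piece $\alpha$, the function $e_X(\alpha)$ is bounded on
$\cF_P$.
\item For each $R$, only finitely many pieces satisfy $e_X(\alpha)\le R$
for some $X\in\cF_P$.
\end{enumerate}
\end{lem}

\begin{proof}
The standard half-collars about the curves $c\in P$ have width
$\operatorname{arcsinh}(1/\sinh(\ell_X(c)/2))$, and they are embedded and
disjoint. On $\cF_P$ this width exceeds $w_X(c)$ by at least a positive
constant. An essential orthogeodesic runs straight through a standard
half-collar at each of its ends. A closed piece is a non-simple closed
geodesic or a power of one, so it is longer than $1$. This gives (1).

From a pair of pants $Z$ remove the half-collars of width $w_X(c)$, and
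call the result $Z^\circ$. It is the double of a truncated right-angled
hexagon. Its shape depends continuously on the boundary lengths of $Z$ in
the compact cube $[0,B]^3$, where length $0$ gives a cusp truncated along
a horocycle of length $1/2$. So all the $Z^\circ$ are uniformly
bi-Lipschitz to a fixed model, by maps that respect the seams. Thus a
given piece has a representative of bounded length in $Z^\circ$. For an
arc we extend it straight through the two half-collars. This gives (2).

Suppose that $e_X(\alpha)\le R$. If $\alpha$ is an arc, delete from its
orthogeodesic the two end segments of lengths $w_X(c)$ and $w_X(c')$. In
both cases we have a path of length at most $R$ that meets $Z^\circ$, so
it goes no deeper than $R$ into any of the removed half-collars. Pushing
it radially into $Z^\circ$ multiplies its length by at most $e^R$. Only
finitely many pieces have representatives of bounded length in the model.
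This gives (3).
\end{proof}

Let $\gamma\in C$ be a class that is not a power of a curve of $P$. If
$i(\gamma,P)=r>0$, then $P$ cuts $\gamma$ into a cyclic sequence of pieces
$\alpha_1,\dots,\alpha_r$, which we call the \emph{type} of $\gamma$. The
distances $d_j$ in the $P$-chain of $\gamma$ are the lengths of the
corresponding orthogeodesics. The classes of the same type as $\gamma$
are exactly the $\gamma[m]$, $m\in\ZZ^r$. If $i(\gamma,P)=0$, then
$\gamma$ is a piece, and we let it be its own type.

\begin{lem}\label{offsets}
Let $i(\gamma,P)>0$. There is a constant $K_\gamma$ such that the offsets
of the $P$-chain of $\gamma$ satisfy $|s_j|\le K_\gamma\ell_X(c_j)$ for
all $X\in\cF_P$.
\end{lem}

\begin{proof}
On each side of $L_j$, the feet of the lifted seams divide $L_j$ into
intervals of length $\ell_X(c_j)/2$. Two distinct perpendiculars on the
same side of $L_j$ cannot have the same foot. So, as $X$ varies, the foot
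of the perpendicular to $L_{j+1}$ either is always the foot of one seam
or always stays in the same interval. The same holds for $L_{j-1}$. The
displacement between the two systems of seams is $\tau_X(c_j)$, up to a
fixed multiple of $\ell_X(c_j)/2$. Since $0\le\tau_X(c_j)\le\ell_X(c_j)$,
the ratio $s_j/\ell_X(c_j)$ is bounded.
\end{proof}

\begin{prop}\label{estimate}
The following hold.
\begin{enumerate}
\item There is a constant $K$ such that, if $X\in\cF_P$ and
$i(\gamma,P)=r>0$, then
\[
\Big|\ell_X(\gamma)-W_X(\gamma)-\sum_{j=1}^re_X(\alpha_j)
-2\sum_{j=1}^r\log\cosh(s_j/2)\Big|\le Kr .
\]
\item For each $\gamma\in C$, the function $\ell_X(\gamma)-W_X(\gamma)$
is nonnegative and bounded on $\cF_P$.
\item For each $R$, the classes that are not powers of curves of $P$ and
satisfy $\ell_X(\gamma)-W_X(\gamma)\le R$ for some $X\in\cF_P$ have
finitely many types.
\end{enumerate}
\end{prop}

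\begin{proof}
We have $\sum d_j=W_X(\gamma)+\sum e_X(\alpha_j)$ and $d_j\ge e_0$. So
(1) follows from \eqref{phi} and \eqref{bounds}. The axis of $\gamma$
crosses the lines of its chain in order, and hence
\begin{equation}\label{lower}
\ell_X(\gamma)-W_X(\gamma)\ge\sum_{j=1}^r e_X(\alpha_j)\ge re_0 .
\end{equation}
For classes that cross $P$, part (2) follows from \eqref{lower}, part
(1), Lemma~\ref{pieces}(2) and Lemma~\ref{offsets}. Part (3) follows from
\eqref{lower} and Lemma~\ref{pieces}(3). For closed pieces both
statements are contained in Lemma~\ref{pieces}, and for powers of curves
of $P$ part (2) is clear.
\end{proof}

\section{Length inequalities and finiteness of matchings}

The coarse estimate of Proposition~\ref{estimate} cannot compare two
classes that differ by a few turns around a very short geodesic. The next
lemma does so.

\begin{lem}\label{monotone}
Let $i(\gamma,P)=r>0$. There is a constant $M$ such that, if
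$m,m'\in\ZZ^r$ differ only in the $j$-th coordinate and
$|m'_j|\ge|m_j|+M$, then $\gamma[m]\preceq_P\gamma[m']$.
\end{lem}

\begin{proof}
Fix $X\in\cF_P$ and all the offsets except the $j$-th one, which we call
$u$. As a function of $u$, the trace \eqref{phi} is
\[
\tr(D(u)Q)=2\sqrt{Q_{11}Q_{22}}\,\cosh\big((u-u^*)/2\big),\qquad
u^*=\log(Q_{22}/Q_{11}),
\]
where $Q$ has positive entries. If $r=1$, then $Q=H(d_1)$ and $u^*=0$.
Otherwise $Q=H(d_j)Q'H(d_{j-1})$, where $Q'$ has nonnegative entries. The
ratio of any two entries of $H(d)$ is at most $\coth(d/2)$, so
\[
|u^*|\le\log\coth(d_j/2)+\log\coth(d_{j-1}/2).
\]
Both $\alpha_{j-1}$ and $\alpha_j$ have an end on $c_j$. For
$d\in\{d_{j-1},d_j\}$ we therefore have $d\ge e_0$ and
$e^{-d}\le e^{-w_X(c_j)}\le\ell_X(c_j)$. Since
$\log\coth(d/2)\le2e^{-d}/(1-e^{-d})$, we get $|u^*|\le K'\ell_X(c_j)$
with $K'=4/(1-e^{-e_0})$.

For $\gamma[m]$ we have $u=s_j+m_j\ell_X(c_j)$, where
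$|s_j|\le K_\gamma\ell_X(c_j)$. Thus $|u-u^*|/\ell_X(c_j)$ differs from
$|m_j|$ by at most $K_\gamma+K'$, and the same is true for $m'$. We may
take $M=2(K_\gamma+K')$.
\end{proof}

We will use Dickson's lemma: every infinite sequence in $\ZZ_{\ge0}^k$
has a subsequence that is nondecreasing in each coordinate. We can now
establish Theorem~\ref{C}.

\setcounter{theore}{2}
\begin{theore}
Every infinite sequence $\gamma_1,\gamma_2,\dots$ in $C$ has two terms
with $i<j$ and $\gamma_i\preceq_P\gamma_j$.
\end{theore}

\begin{proof}
We may assume that the terms are distinct, and we pass to subsequences
freely. If infinitely many terms are powers of curves of $P$, we take two
powers of the same curve. So assume that none of them is. By Dickson's
lemma we may also assume that $i(\gamma_k,c)$ is nondecreasing in $k$ for
each $c\in P$. Then $W_X(\gamma_k)\ge W_X(\gamma_1)$ for all $X$.

Suppose first that infinitely many types occur. By
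Proposition~\ref{estimate}(2) there is $R$ such that
$\ell_X(\gamma_1)\le W_X(\gamma_1)+R$ on $\cF_P$. By
Proposition~\ref{estimate}(3) there is $k>1$ such that
$\ell_X(\gamma_k)>W_X(\gamma_k)+R$ on $\cF_P$. Thus
$\gamma_1\preceq_P\gamma_k$.

Otherwise we may assume that $\gamma_k=\gamma[m^{(k)}]$ for a fixed
$\gamma$, and that each coordinate of $m^{(k)}$ either is constant or
tends to infinity in absolute value. For large $k$ we pass from $m^{(1)}$
to $m^{(k)}$ one coordinate at a time, and Lemma~\ref{monotone} gives
$\gamma_1\preceq_P\gamma_k$.
\end{proof}

\begin{cor}\label{shortest}
Every nonempty set $A\subseteq C$ has a finite subset $A_0$ such that,
for each $X\in\cF_P$, the minimum of $\ell_X$ on $A$ is attained on
$A_0$.
\end{cor}

\begin{proof}
Otherwise we could choose $\gamma_1,\gamma_2,\dots$ in $A$ so that each
term is strictly shorter than all the preceding ones at some point of
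$\cF_P$. This contradicts Theorem~\ref{C}.
\end{proof}

\setcounter{theore}{1}
\begin{theore}
There are finitely many bijections $f_1,\dots,f_N:C\to C$ such that every
isospectral pair $(X,Y)\in\cF_P\times\cF_{P'}$ satisfies
$\ell_Y\circ f_i=\ell_X$ for some $i$.
\end{theore}

\begin{proof}
Let $I$ be the set of isospectral pairs in $\cF_P\times\cF_{P'}$. For a
bijection $f:A\to A'$ between subsets of $C$, put
\[
Z_f=\{(X,Y)\in I:\ \ell_Y(f\gamma)=\ell_X(\gamma)\ \text{ for all }
\gamma\in A\}.
\]
The holonomies of $X$ and $Y$ lift to representations
$\rho,\rho':G\to SL(2,\RR)$. The equation
$\ell_Y(f\gamma)=\ell_X(\gamma)$ says that
$\tr^2\rho'(f\gamma)=\tr^2\rho(\gamma)$, which is polynomial in the
entries of the images of the generators of $G$. By Hilbert's basis
theorem, $Z_f$ is already defined by the restriction of $f$ to a finite
subset of $A$.

Suppose that the theorem fails. Then the sets $I-Z_f$, for bijections
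$f:C\to C$, have the finite intersection property. Let $\omega$ be an
ultrafilter on $I$ that contains them all. Call a bijection $f:A\to A'$
\emph{admissible} if $Z_f\in\omega$. The empty map is admissible. By the
previous paragraph, so is the union of an increasing family of admissible
maps. Hence there is a maximal admissible map $f:A\to A'$.

For $(X,Y)\in Z_f$, the values of $\ell_X$ on $C-A$ and of $\ell_Y$ on
$C-A'$ are the same, with multiplicities, because $X$ and $Y$ are
isospectral and all multiplicities are finite. So the two complements are
either both empty or both nonempty. By the choice of $\omega$ they are
nonempty, and the minima of the two functions on them agree.

Let $A_0\subseteq C-A$ and $A_0'\subseteq C-A'$ be the finite sets given
by Corollary~\ref{shortest} for $P$ and $P'$. Every $(X,Y)\in Z_f$ then
satisfies $\ell_X(\gamma)=\ell_Y(\gamma')$ for some $\gamma\in A_0$ and
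$\gamma'\in A_0'$. Thus $Z_f$ is a finite union of sets $Z_{f'}$, where
$f'$ extends $f$ by one element. One of these sets belongs to $\omega$,
contrary to the maximality of $f$.
\end{proof}

\section{Pinching}

When some curves $c\in P$ are pinched, the leading part of the length of
$\gamma$ is a combination of the numbers $i(\gamma,c)$, which are its
translation lengths on the trees dual to these curves. We also need the
bounded term that comes next. It controls the type of $\gamma$, and it
does not see the winding around the pinched curves.

\begin{defn}\label{controls}
Let $X,Y\in\cT(S)$ and let $\mu,\mu'$ be multicurves. We say that
$(Y,\mu')$ \emph{follows} $(X,\mu)$ if the following holds for every
$\gamma\in C$ with $r=i(\gamma,\mu)>0$. There are finitely many classes
$\gamma'_1,\dots,\gamma'_k$ that cross $\mu'$ such that for every
$m\in\ZZ^r$ we have
\[
\ell_X(\gamma[m])=\ell_Y(\gamma'_i[m'])
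\]
for some $i$ and $m'$. Here $\gamma[m]$ is formed with respect to $\mu$,
and $\gamma'_i[m']$ with respect to $\mu'$.
\end{defn}

\begin{prop}\label{pinch}
Let $X_n\in\cF_P$ and $Y_n\in\cF_{P'}$, and let $f:C\to C$ be a map such
that $\ell_{Y_n}\circ f=\ell_{X_n}$ for all $n\ge1$. Suppose that the
$X_n$-lengths of the curves of a nonempty set $\mu\subseteq P$ tend to
$0$, and that those of $P-\mu$ are bounded away from $0$. Suppose the
same for $Y_n$ and a possibly empty set $\mu'\subseteq P'$. Then $\mu'$
is nonempty, and $(Y_n,\mu')$ follows $(X_n,\mu)$ for every $n$.
\end{prop}

\begin{proof}
Fix $\gamma$ with $r=i(\gamma,\mu)>0$. For $p\in\ZZ_{\ge0}^{\mu'}$ put
\[
V_n=2\sum_{c\in\mu}i(\gamma,c)\,w_{X_n}(c),\qquad
V'_n(p)=2\sum_{c\in\mu'}p_c\,w_{Y_n}(c).
\]
Then $V_n\to\infty$, and $W_{X_n}(\gamma)-V_n$ is nonnegative and
bounded.

Let $m\in\ZZ^r$. The class $\gamma[m]$ has the same type as $\gamma$. In
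its $P$-chain, the offsets at the crossings with $P-\mu$ are those of
$\gamma$. By Lemma~\ref{offsets} they are bounded, while the offsets at
the crossings with $\mu$ tend to $0$ as $n\to\infty$. By
Proposition~\ref{estimate} and Lemma~\ref{pieces}(2), there is a constant
$R_1$, \emph{independent of $m$}, such that
\begin{equation}\label{R1}
0\le\ell_{X_n}(\gamma[m])-V_n\le R_1
\end{equation}
for all $n$ greater than some number depending on $m$.

Put $\gamma'=f(\gamma[m])$ and $p=(i(\gamma',c))_{c\in\mu'}$. By
Proposition~\ref{estimate}(2), the sequence
$\ell_{Y_n}(\gamma')-V'_n(p)$ is bounded. By \eqref{R1}, $p$ therefore
belongs to the set
\[
E=\{p\in\ZZ_{\ge0}^{\mu'}:\ \text{the sequence }V'_n(p)-V_n
\text{ is bounded}\}.
\]
This set does not depend on $m$. It does not contain $0$, so $\mu'$ is
nonempty and $\gamma'$ crosses $\mu'$. Since $w_{Y_n}(c)\to\infty$ for
$c\in\mu'$, no two distinct elements of $E$ are comparable
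coordinatewise. By Dickson's lemma $E$ is finite. Hence there is $R_2$
such that $|V'_n(p)-V_n|\le R_2$ for all $p\in E$ and all $n$.

Let $W'$ denote the function $W$ for $P'$. For each $m$ and all large $n$
we obtain
\[
\ell_{Y_n}(\gamma')-W'_{Y_n}(\gamma')\le\ell_{Y_n}(\gamma')-V'_n(p)
\le R_1+R_2 .
\]
By Proposition~\ref{estimate}(3), the classes $\gamma'=f(\gamma[m])$ have
finitely many types. By Proposition~\ref{estimate}(1), for large $n$ the
offsets in the $P'$-chain of $\gamma'$ are bounded by a constant that
does not depend on $m$.

Choose one class of each of these types, and write $\gamma'$ as the
result of winding the chosen class around the curves of $P'$. The lengths
of the curves of $P'-\mu'$ are bounded away from $0$. So the bound on the
offsets, together with Lemma~\ref{offsets}, bounds the number of turns at
every crossing with $P'-\mu'$. Hence there are finitely many classes
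$\gamma'_i$ such that every $f(\gamma[m])$ is obtained from one of them
by winding around the curves of $\mu'$ only. Since
$\ell_{Y_n}\circ f=\ell_{X_n}$ for every $n$, the proposition follows.
\end{proof}

\section{Trace identities for winding families}

From now on we work with two fixed surfaces. We need two known results.
The first is the theorem of Laurent~\cite{La} on subvarieties of tori, in
the following form.

\begin{thm}[Laurent]\label{laurent}
Let $U$ be a finitely generated abelian group, let
$\chi:U\to(\mathbb C^*)^k$ be a homomorphism and let $Z$ be an algebraic
subvariety of $(\mathbb C^*)^k$. Then $\chi^{-1}(Z)$ is a finite union of
cosets of subgroups of $U$.
\end{thm}

The second is B.~H.~Neumann's lemma~\cite{Ne}: if a group is the union of
finitely many cosets of subgroups, then it is the union of those among
them whose subgroups have finite index.

Identify the universal covers of $X$ and $Y$ with $\HH$. Let $\cL$ be the
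set of lifts of the geodesics of $\mu$ in $X$, and let $\cL'$ be the set
of lifts of the geodesics of $\mu'$ in $Y$.

\begin{prop}\label{chains}
Suppose that $(Y,\mu')$ follows $(X,\mu)$, and let $\gamma\in C$ satisfy
$r=i(\gamma,\mu)\ge3$. Then some isometry of $\HH$ takes all the lines of
the $\mu$-chain of $\gamma$ to lines of $\cL'$.
\end{prop}

\begin{proof}
Let $d,s\in\RR^r$ be the distances and the offsets of the $\mu$-chain of
$\gamma$. We first produce a trace identity and then analyze it.

For each class $\gamma'_i$ of Definition~\ref{controls}, consider the set
of pairs $(m,m')$ with $\ell_X(\gamma[m])=\ell_Y(\gamma'_i[m'])$. By
\eqref{phi}, this is an equation between Laurent polynomials in the
numbers $e^{m_j\ell_X(c_j)/2}$ and $e^{m'_k\ell_Y(c'_k)/2}$. By
Theorem~\ref{laurent}, its set of solutions is a finite union of cosets.
As $i$ varies, the projections of these cosets to the $m$-coordinates
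cover $\ZZ^r$. By Neumann's lemma, one of the projections contains $0$
and is a subgroup of finite index.

Let $(0,m'_0)$ belong to the corresponding coset, and put
$\gamma'=\gamma'_i[m'_0]$. Let $d',s'\in\RR^{r'}$ be the data of the
$\mu'$-chain of $\gamma'$. In the subgroup underlying the coset, choose a
subgroup that projects isomorphically onto a finite index subgroup of
$\ZZ^r$. It gives a linear map $T:\RR^r\to\RR^{r'}$ such that
\begin{equation}\label{identity}
\Phi(d,s+y)=\Phi(d',s'+Ty)
\end{equation}
for all $y$ in a lattice of $\RR^r$. Both sides are linear combinations
of exponentials of real linear forms in $y$. Distinct forms give distinct
characters of the lattice, and distinct characters are linearly
independent. So \eqref{identity} holds for all $y\in\RR^r$.

All the coefficients in \eqref{phi} are positive, so no terms cancel on
either side. Hence the two sets of linear forms
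\[
\{\langle\sigma,y\rangle:\sigma\in\{\pm1\}^r\}\quad\text{and}\quad
\{\langle\sigma',Ty\rangle:\sigma'\in\{\pm1\}^{r'}\}
\]
coincide. In particular $\sum_k\sigma'_kT_{kj}=\pm1$ for every $j$ and
every $\sigma'$. This forces $\sum_k|T_{kj}|=1$. If the $j$-th column had
two nonzero entries, then changing the sign of its smallest nonzero term
in this sum would give a value in $[0,1)$. So each column of $T$ has
exactly one nonzero entry, and this entry is $\pm1$. Different columns
have their nonzero entries in different rows, since every $\sigma$ must
occur. Thus exactly $r$ of the $r'$ offsets on the right side of
\eqref{identity} depend on $y$.

Keep only the corresponding lines of the chain of $\gamma'$. They form a
chain of period $r$ in $\cL'$, with some data $d'',s''\in\RR^r$. The
product of the constant matrices between two consecutive variable factors
carries a frame on one retained line to a frame on the next. So it has
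the form $D(a)H(d''_k)D(b)$, and the numbers $a,b$ are the corrections
that turn the old offsets into the new ones. Therefore \eqref{identity}
becomes
\[
\Phi(d,s+y)=\Phi\big(d'',(s''_k+\eta_ky_{\pi(k)})_{k=1}^r\big),
\]
where $\pi$ is a permutation of the indices and $\eta_k=\pm1$.

Put $J_j=\frac12\log\coth(d_j/2)$ and $J''_k=\frac12\log\coth(d''_k/2)$.
These numbers are positive. Taking logarithms of the coefficients of
$e^{\langle\sigma,y\rangle/2}$ on the two sides, we find that the
functions
\[
\sum_j\frac{s_j}2\sigma_j+\sum_jJ_j\sigma_j\sigma_{j+1}
\quad\text{and}\quad
\sum_k\frac{\eta_ks''_k}2\sigma_{\pi(k)}
+\sum_k\eta_k\eta_{k+1}J''_k\sigma_{\pi(k)}\sigma_{\pi(k+1)}
\]
on $\{\pm1\}^r$ differ by a constant. Square-free monomials are linearly
independent on $\{\pm1\}^r$. Since $r\ge3$, the $r$ quadratic monomials
in each function are distinct. Comparing them, we see that $\pi$
preserves or reverses the cyclic order, that all the $\eta_k$ are equal
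to a single sign $\eta$, and that corresponding distances are equal. The
linear terms give $s''_k=\eta s_{\pi(k)}$.

So the two chains have the same distances and offsets, up to a shift or
reversal of the indices and a common sign of the offsets. Hence they are
congruent.
\end{proof}

\section{From congruent chains to commensurability}

The isometry given by Proposition~\ref{chains} depends on $\gamma$. We
now show that one isometry works for all the lines at once.

\begin{prop}\label{comm}
If $(Y,\mu')$ follows $(X,\mu)$, then $X$ and $Y$ are commensurable.
\end{prop}

\begin{proof}
Let $\Gamma$ and $\Gamma'$ be the Fuchsian groups of $X$ and $Y$. By a
\emph{copy} we mean the image of $\cL'$ under an isometry of $\HH$.

The surface $Y$ has only finitely many orthogeodesics of a given length
with ends on $\mu'$. So the ordered pairs of lines of $\cL'$ at a given
positive distance form finitely many $\Gamma'$-orbits. Only two
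isometries preserve each line of such a pair. This has two consequences:
\begin{itemize}
\item[(a)] two lines at positive distance belong to only finitely many
copies;
\item[(b)] $\Gamma'$ has finite index in the stabilizer of $\cL'$ in
$Isom(\HH)$.
\end{itemize}

Fix distinct lines $L_0,L_1\in\cL$, and let $\cM_1,\dots,\cM_k$ be the
copies that contain both. Say that $L\in\cL$ is \emph{far} if $L_1$
separates $L$ from $L_0$. For $L=L_1$ and for each far line $L$, let
$I(L)\subset\partial\HH$ be the open arc that $L$ cuts off on the side
away from $L_0$.

Let $L$ be far. The pairs of fixed points of the hyperbolic elements of
$\Gamma$ are dense in $\partial\HH\times\partial\HH$, so the axis of some
element crosses $L_0$ and $L$. This axis also crosses every line of $\cL$
that separates them. Applying Proposition~\ref{chains} to the cube of the
element, we find that some $\cM_i$ contains $L$ and all these separating
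lines.

For $\xi\in I(L_1)$ let $\cL(\xi)$ be the set of far lines $L$ with
$\xi\in I(L)$. These lines are nested, so every finite subset of
$\cL(\xi)$ lies in some $\cM_i$. As there are finitely many $\cM_i$, the
whole of $\cL(\xi)$ lies in one of them. Thus the sets
\[
I_i=\{\xi\in I(L_1):\ \cL(\xi)\subseteq\cM_i\}
\]
cover $I(L_1)$. They are closed in $I(L_1)$, since the complement of
$I_i$ is a union of arcs $I(L)$. Hence some $I_i$ contains an open arc
$I$. Every line $L\in\cL$ with both endpoints in $I$ is far and has
$I(L)\subseteq I$, so it belongs to $\cM_i$.

Choose $a\in\Gamma$ whose repelling fixed point lies in $I$ and whose
axis crosses a line of $\cL$. Distinct axes of $\Gamma$ have no common
endpoint, so the attracting fixed point of $a$ is not an endpoint of any
line of $\cL$. Each line of $\cL$ therefore has both endpoints in $a^nI$
for all large $n$, and then it belongs to the copy $a^n\cM_i$. This
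applies in particular to $L_0$ and $L_1$. By (a), one copy $\cM$ is equal
to $a^n\cM_i$ for infinitely many $n$. We conclude that
$\cL\subseteq\cM$.

By (a) again, the copies that contain $\cL$ form a finite set, and
$\Gamma$ permutes them. So a finite index subgroup $\Gamma_0$ of $\Gamma$
preserves $\cM$. Write $\cM=h\cL'$. By (b), the group
$\Gamma_0\cap h\Gamma'h^{-1}$ has finite index in $\Gamma_0$. It is
therefore cocompact, and it has finite index in both $\Gamma$ and
$h\Gamma'h^{-1}$.
\end{proof}

We can now prove the main result.

\setcounter{theore}{0}
\begin{theore}
For every $g\ge 2$ there is $\varepsilon(g)>0$ such that, if a closed
orientable hyperbolic surface $X$ of genus $g$ has a closed geodesic of
length less than $\varepsilon(g)$, then every hyperbolic surface
isospectral to $X$ is commensurable with $X$.
\end{theore}

\begin{proof}
Here, as throughout the paper, surfaces are closed and orientable.
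Suppose that $(X_n,Y_n)$ is a sequence of isospectral, incommensurable
pairs of genus $g$ such that the systole of $X_n$ tends to $0$. After
choosing markings and passing to a subsequence, we may assume that
$X_n\in\cF_P$ and $Y_n\in\cF_{P'}$ for fixed $P$ and $P'$. By
Theorem~\ref{B} we may also assume that $\ell_{Y_n}\circ f=\ell_{X_n}$
for a single bijection $f$ and all $n$. Finally, we may assume that the
$X_n$-length of each curve of $P$, and the $Y_n$-length of each curve of
$P'$, either tends to $0$ or is bounded away from $0$.

Let $\mu\subseteq P$ and $\mu'\subseteq P'$ consist of the curves whose
lengths tend to $0$. By \eqref{lower} and Lemma~\ref{pieces}(1), every
class that is not a power of a curve of $P$ has length at least $e_0$ on
$\cF_P$. So $\mu$ is nonempty. By Proposition~\ref{pinch}, $(Y_1,\mu')$
follows $(X_1,\mu)$. By Proposition~\ref{comm}, $X_1$ and $Y_1$ are
commensurable, which is a contradiction.
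\end{proof}

\section{Examples}

\begin{exmp}\label{ex:sunada}
The word ``commensurable'' in Theorem~\ref{A} cannot be replaced by
``isometric''. Let $Q$ be a finite group with non-conjugate subgroups
$Q_1,Q_2$ that meet each conjugacy class of $Q$ in the same number of
elements. Take a closed surface $\Sigma$ of genus at least $3$ and a
surjection $\pi_1(\Sigma)\to Q$. For every hyperbolic structure on
$\Sigma$, the covers corresponding to $Q_1$ and $Q_2$ are
isospectral~\cite{Su}. For a generic structure the Fuchsian group of
$\Sigma$ is its own commensurator, and then the covers are not isometric.
Pinching a curve on $\Sigma$ gives such pairs, of a fixed genus, with
arbitrarily short closed geodesics. See \cite[Chapters 11 and 12]{Bu} for
explicit constructions.
\end{exmp}

\begin{exmp}\label{ex:twist}
No bound $L=L(g)$ has the property that two surfaces whose length spectra
agree up to $L$ are isospectral. Indeed, let $c$ be a geodesic of length
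$\ell<1$ on $X$, and twist $X$ along $c$. The classes disjoint from $c$
keep their lengths, and the others remain longer than $2\log(1/\ell)$.
The twists produce uncountably many isometry classes, and only finitely
many of them are isospectral to $X$, by \cite{Mc}. Thus the uniformity in
Theorem~\ref{B} does not come from a uniform cutoff in the spectrum.
\end{exmp}

\begin{exmp}
For any $a,b\in G$, the elements $a^2b^{-1}ab$ and $a^2bab^{-1}$ have the
same length at every point of $\cT(S)$; see \cite{Ho,Le}. They are in
general not conjugate, even up to inversion. A bijection $f$ with
$\ell_Y\circ f=\ell_X$ can be composed with any permutation of $C$ that
preserves the hyperbolic equivalence classes. So even when $X=Y$, the map
$f$ need not respect the topology of curves. For this reason
Proposition~\ref{chains} uses a whole family of winding curves, and it
makes no claim about the image of an individual class under $f$.
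\end{exmp}

\section{Open Problems}

\begin{prob}
Are all isospectral closed hyperbolic surfaces commensurable?
\end{prob}

By Theorems~\ref{A} and~\ref{B}, the counterexamples of genus $g$ would
lie on finitely many algebraic families, inside a compact part of moduli
space. A family of positive dimension always has ideal points over
$\mathbb C$, and these give actions of $G$ on trees. It would be
interesting to find a version of Proposition~\ref{pinch} for such
actions. Isolated pairs, whose traces are algebraic, seem to require a
different idea.

\begin{prob}
Give an explicit value of $\varepsilon(g)$ in Theorem~\ref{A}, and an
explicit bound for $N$ in Theorem~\ref{B}.
\end{prob}

\begin{prob}[Length sets]
Does Theorem~\ref{A} remain true if we only assume that $X$ and $Y$ have
the same set of lengths, without multiplicities?
\end{prob}

Multiplicities enter our argument only through Theorem~\ref{B}. Surfaces
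with the same set of lengths can have different genera~\cite{LMNR}.

\begin{prob}[Three-manifolds]
Given $V>0$, is there $\varepsilon>0$ such that isospectral closed
hyperbolic $3$-manifolds of volume at most $V$ with a closed geodesic
shorter than $\varepsilon$ are commensurable?
\end{prob}

\begin{thebibliography}{99}

\bibitem{Bo} A.~Borel, \emph{Commensurability classes and volumes of
hyperbolic $3$-manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)
\textbf{8} (1981), 1--33.

\bibitem{Bu} P.~Buser, \emph{Geometry and spectra of compact Riemann
surfaces}, Progress in Mathematics 106, Birkh\"auser, 1992.

\bibitem{Ho} R.~Horowitz, \emph{Characters of free groups represented in
the two-dimensional special linear group}, Comm. Pure Appl. Math.
\textbf{25} (1972), 635--649.

\bibitem{Hu} H.~Huber, \emph{Zur analytischen Theorie hyperbolischer
Raumformen und Bewegungsgruppen}, Math. Ann. \textbf{138} (1959), 1--26.

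\bibitem{KLSS} I.~Kapovich, G.~Levitt, P.~Schupp and V.~Shpilrain,
\emph{Translation equivalence in free groups}, Trans. Amer. Math. Soc.
\textbf{359} (2007), 1527--1546.

\bibitem{La} M.~Laurent, \emph{\'Equations diophantiennes
exponentielles}, Invent. Math. \textbf{78} (1984), 299--327.

\bibitem{Le} C.~Leininger, \emph{Equivalent curves in surfaces}, Geom.
Dedicata \textbf{102} (2003), 151--177.

\bibitem{LMNR} C.~Leininger, D.~B.~McReynolds, W.~Neumann and A.~Reid,
\emph{Length and eigenvalue equivalence}, Int. Math. Res. Not. (2007),
Art. ID rnm135.

\bibitem{LSV} A.~Lubotzky, B.~Samuels and U.~Vishne, \emph{Division
algebras and noncommensurable isospectral manifolds}, Duke Math. J.
\textbf{135} (2006), 361--379.

\bibitem{Ma} G.~Margulis, \emph{Discrete subgroups of semisimple Lie
groups}, Springer, 1991.

\bibitem{Mc} H.~McKean, \emph{Selberg's trace formula as applied to a
compact Riemann surface}, Comm. Pure Appl. Math. \textbf{25} (1972),
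225--246.

\bibitem{Ne} B.~H.~Neumann, \emph{Groups covered by permutable subsets},
J. London Math. Soc. \textbf{29} (1954), 236--248.

\bibitem{Pa} H.~Parlier, \emph{Interrogating surface length spectra and
quantifying isospectrality}, Math. Ann. \textbf{370} (2018), 1759--1787.

\bibitem{PR} G.~Prasad and A.~Rapinchuk, \emph{Weakly commensurable
arithmetic groups and isospectral locally symmetric spaces}, Publ. Math.
Inst. Hautes \'Etudes Sci. \textbf{109} (2009), 113--184.

\bibitem{Ra} B.~Randol, \emph{The length spectrum of a Riemann surface is
always of unbounded multiplicity}, Proc. Amer. Math. Soc. \textbf{78}
(1980), 455--456.

\bibitem{Re1} A.~Reid, \emph{Isospectrality and commensurability of
arithmetic hyperbolic $2$- and $3$-manifolds}, Duke Math. J. \textbf{65}
(1992), 215--228.

\bibitem{Re2} A.~Reid, \emph{Traces, lengths, axes and commensurability},
Ann. Fac. Sci. Toulouse Math. (6) \textbf{23} (2014), 1103--1118.

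\bibitem{Su} T.~Sunada, \emph{Riemannian coverings and isospectral
manifolds}, Ann. of Math. (2) \textbf{121} (1985), 169--186.

\bibitem{Vi} M.-F.~Vign\'eras, \emph{Vari\'et\'es riemanniennes
isospectrales et non isom\'etriques}, Ann. of Math. (2) \textbf{112}
(1980), 21--32.

\bibitem{Wo} S.~Wolpert, \emph{The length spectra as moduli for compact
Riemann surfaces}, Ann. of Math. (2) \textbf{109} (1979), 323--351.

\end{thebibliography}

\end{document}
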